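\documentclass[a4paper,11pt]{amsart}
\usepackage[cm]{fullpage}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\trop}{trop}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\conv}{conv}

\title{Generic Torelli theorem for Batyrev mirror families with many parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $Y$ be a toric Fano manifold of dimension $n\geq 4$. The Batyrev mirrors of its anticanonical hypersurfaces form a family of Calabi--Yau varieties with $b_2(Y)$ parameters. We prove that a very general member is determined by its rational Hodge structure when the pseudo-index of $Y$ is at least three, and also when $Y$ is a product of projective spaces and $n\geq 5$. The Hodge structure moreover determines $Y$ among all toric Fano manifolds of dimension $n$. Earlier generic Torelli theorems for Batyrev mirror families of this kind concern one or two parameters. The proof recovers a distinguished family of pencils from the variation of Hodge structure, by estimating Hodge norms along arbitrary degenerations in terms of their tropicalizations.
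\end{abstract}

\maketitle

\section{Introduction}\label{sc:intro}

Usui \cite{Usu08} proved that the period map of the quintic mirror family is generically injective. Shirakawa \cite{Shi09} and Hayama--Kanazawa \cite{HK} extended his theorem to many other one-parameter families of Calabi--Yau threefolds, and Chen--Deng \cite{CD24} computed the degree of the period map for three families of toric hypersurfaces with two parameters. The generic Torelli problem asks for such a statement for other Calabi--Yau families. Its answer is not always affirmative \cite{Sze00,OR18}. In one parameter, one can count the preimages of a boundary point of the period image. With many parameters, it is difficult even to list the degenerations that could give the same boundary point. In this article we solve the problem for a class of mirror families in which both the dimension and the number of parameters are unbounded.

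\subsection{Main result}\label{sc:main}

Let $M$ be a lattice of rank $n\geq 4$. We set $N:=\Hom(M,\Z)$ and $T:=\Hom(M,\C^*)$. Let $\Delta\subset M_\R$ be a smooth Fano polytope, i.e., a lattice polytope with $0$ in its interior such that the vertices of each facet form a basis of $M$. We write $V$ for its set of vertices, and $A:=\Delta\cap M=V\cup\{0\}$. The cones over the faces of $\Delta$ define a toric Fano manifold $Y$ of Picard number $r:=|V|-n$. The \emph{pseudo-index} of $Y$ is the minimum of $-K_Y\cdot C$ over rational curves $C\subset Y$.

The mirror family \cite{Bat94} of the anticanonical hypersurfaces in $Y$ consists of Calabi--Yau compactifications of
\[
Z_f:=\{z\in T\mid f(z)=0\},\qquad f=a_0+\sum_{u\in V}a_uz^u\quad(a_0\in\C,\ a_u\in\C^*).
\]
Up to translation by $T$, these polynomials are parametrized by
\[
P:=\C\times S,\qquad S:=(\C^*)^V/T\cong(\C^*)^r .
\]
One obtains a family over $P$ by setting $a_u=1$ for the vertices of one facet. Let $U\subset P$ be the open subset where the scheme $Z_f$ is smooth. Since the proper faces of $\Delta$ are unimodular simplices, every $f\in P$ is nondegenerate along them. Hence
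\[
H_f:=W_{n+1}H^n(T\setminus Z_f,\Q)\cong \bigl(W_{n-1}H^{n-1}(Z_f,\Q)\bigr)(-1)
\]
forms a polarizable variation of Hodge structure over $U$. Up to the Tate twist, $H_f$ is the image in $H^{n-1}(Z_f,\Q)$ of the middle cohomology of any smooth compactification of $Z_f$.

Let $\Delta'\subset M'_\R$ be a second smooth Fano polytope of dimension $n$. The objects attached to it carry a prime. We say that $f\in U$ and $f'\in U'$ are \emph{equivalent} if they become equal after an isomorphism $(M,\Delta)\cong(M',\Delta')$, a translation of the torus, and multiplication by a constant. In that case $Y\cong Y'$ and $Z_f\cong Z_{f'}$.

\begin{theorem}\label{th:main}
Let $Y$ and $Y'$ be toric Fano manifolds of dimension $n\geq4$. Assume that one of the following holds:
\begin{enumerate}
\item The pseudo-index of $Y'$ is at least $3$.
\item $Y'$ is a product of projective spaces and $n\geq5$.
\end{enumerate}
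Let $f\in U$ be very general, and let $f'\in U'$ be arbitrary. Then $H_f$ and $H_{f'}$ are isomorphic as rational Hodge structures if and only if $f$ and $f'$ are equivalent.
\end{theorem}

Here ``very general'' means outside a countable union of proper subvarieties. The isomorphism need not respect lattices or polarizations. Taking $Y=Y'$, we get the following.

\begin{corollary}\label{cr:main}
If $Y$ satisfies {\rm(1)} or {\rm(2)}, then the period map of the mirror family, defined on $U/(\C^*\times\Aut(M,\Delta))$, has degree one onto its image.
\end{corollary}

Condition (1) is preserved by products. It holds for the bundles $\PP(\mathcal O\oplus\mathcal O(k_1)\oplus\dots\oplus\mathcal O(k_a))$ over $\PP^b$ with $a\geq2$, $k_i\geq0$ and $\sum k_i\leq b-2$. For $n=4$, the theorem covers the mirrors of the quintic and of the bicubic threefold. The analogous statement for $n\leq3$ is false because of isogenies. We do not settle the case of a general $Y'$ of pseudo-index one or two.

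The idea of the proof is to show that the pencils $\C\times\{s\}\subset P$, along which only the constant term varies, are intrinsic to the variation of Hodge structure. Once this is known, we recover $\Delta$ and $f$ from the periods near $a_0=\infty$.

\subsection{Related work}

Generic Torelli theorems for projective hypersurfaces are due to Donagi \cite{Don83} and Voisin \cite{Voi99,Voi22}, among others. They are based on the Jacobian ring. We follow \cite{Voi22} in spreading out an isomorphism of rational Hodge structures and in characterizing a distinguished family of curves in the moduli space. Our characterization uses growth conditions along the whole curve instead of infinitesimal conditions. For infinitesimal Torelli theorems for nondegenerate toric hypersurfaces, see \cite{Gie26}.

Cutting a period integral into pieces according to its dominant monomials is the method of Abouzaid--Ganatra--Iritani--Sheridan \cite{AGIS20}. We apply such a decomposition to Hodge norms, allowing the pieces to be singular. We also use their asymptotic formula, in the version for arbitrary complex coefficients proved by Yamamoto \cite{Yam24}. Volumes of degenerating Calabi--Yau manifolds are described in terms of normal crossing models in \cite{BJ17}.

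\subsection{Organization of this article}

Section~\ref{sc:periods} describes the periods near a nodal hypersurface and near $a_0=\infty$. Section~\ref{sc:norm} contains the estimates of Hodge norms, and Section~\ref{sc:sing} determines the singularities that enter them. Theorem~\ref{th:main} is proved in Section~\ref{sc:proof} and illustrated in Section~\ref{sc:ex}.

\section{Periods along pencils}\label{sc:periods}

In this section and the next, $\Delta$ is any smooth Fano polytope of dimension $n\geq4$. We set $\omega:=\bigwedge_{i=1}^n dz_i/z_i$, $\theta_i:=z_i\,\partial/\partial z_i$, and $\Omega:=[\omega/f]\in H_f\otimes\C$. A \emph{period} is a local holomorphic function on $U$ of the form $\int_\gamma\omega/f$ with $\gamma\in H_n(T\setminus Z_f,\C)$. We identify $\C^A$ with the space of polynomials supported in $A$. The tangent space of $P$ at $f$ is $\C^A/\langle\theta_1f,\dots,\theta_nf\rangle$, and $\nabla_v\Omega=-[v\omega/f^2]$.

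\subsection{Nodal hypersurfaces}

\begin{proposition}\label{pr:imm}
Let $f\in P$ be such that $Z_f$ has at most ordinary double points. If $v\in\C^A$ and $v\omega/f^2$ is exact on $T\setminus Z_f$, then $v\in\langle\theta_1f,\dots,\theta_nf\rangle$. Consequently, the periods over cycles in $T\setminus Z_f$ define an immersion of a neighborhood of $f$ in $P$.
\end{proposition}

\begin{proof}
Take a smooth projective toric compactification of $T$ whose fan refines the normal fan of $\Delta$, and blow up the nodes of $Z_f$. Let $Z$ be the closure of the strict transform of $Z_f$, and let $D$ be the sum of the toric boundary and the exceptional divisors. Then $D+Z$ has normal crossings. The order of $v\omega/f^2$ along an exceptional divisor is at least $n-5\geq-1$. Hence this form is a global section of the second term of the complex
\[
\Omega^{n-1}(\log D)(Z)\xrightarrow{\ d\ }\Omega^n(\log D)(2Z).
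\]
This complex is quasi-isomorphic to $F^{n-1}\Omega^\bullet(\log(D+Z))$, by the local comparison of the pole order and Hodge filtrations (cf.~\cite[Section 3.1]{Del71}). Its hypercohomology therefore injects into $H^\bullet(T\setminus Z_f,\C)$ \cite[Corollaire 3.2.13]{Del71}. It follows that $v\omega/f^2=d\beta$ for a global section $\beta$ of the first term. By Hartogs' theorem at the nodes, $\beta=\sum_i(g_i/f)\,\iota_{\theta_i}\omega$ with $g_i\in\C^A$. Thus $v=\sum_i(f\theta_ig_i-g_i\theta_if)$. Since $a_u\neq0$ for $u\in V$, we can rewrite this as
\begin{equation}\label{eq:v}
v=\sum_{m\in A}\psi_0(m)a_mz^m+\sum_{u\in V}\sum_{m\in A}\psi_u(m)a_ua_mz^{u+m}
\end{equation}
with affine functions $\psi_u\colon M_\R\to\C$ for $u\in A$.

The support of $v$ lies in the interior of $2\Delta$. Comparing coefficients at the vertices of $2\Delta$ and at the midpoints of its edges, we get
\[
\psi_u(u)=0\quad(u\in V),\qquad \psi_u(m)+\psi_m(u)=0\quad([u,m]\text{ an edge of }\Delta).
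\]
These equations say that the gradients of the $\psi_u$ form an infinitesimal flex of the edge graph of $\Delta$. A simplicial convex polytope of dimension at least $3$ is infinitesimally rigid \cite{Whi84}. Hence the flex is an infinitesimal Euclidean motion. This means that $\psi_u(m)=\Psi(u,m)$ for all $u\in V$, where $\Psi$ is alternating and affine in each variable.

The terms of \eqref{eq:v} with $u,m\in V$ now cancel. What remains is $v=\sum_m\psi(m)a_mz^m$ with $\psi:=\psi_0+a_0\Psi(\cdot,0)$. Hence $v\equiv cf$ modulo the $\theta_if$, for some $c\in\C$. The forms $(\theta_if)\omega/f^2$ are exact, while the nonzero logarithmic form $\omega/f$ is not. Therefore $c=0$.
\end{proof}

The set of interior lattice points of $2\Delta$ is $A$. By \cite[Proposition 9.2]{Bat93}, the space $F^{n-1}H_f$ for $f\in U$ thus consists of the classes $[v\omega/f^2]$ with $v\in\C^A$. Proposition~\ref{pr:imm} gives
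\begin{equation}\label{eq:hodge}
\dim F^{n-1}H_f=r+1 .
\end{equation}

\subsection{The tropical limit}\label{sc:limit}

We set
\[
L:=\Bigl\{\ell\in\Z^V\Bigm|\sum_u\ell_uu=0\Bigr\}=H_2(Y,\Z),\qquad L_+:=L\cap\Z_{\geq0}^V,\qquad|\ell|:=\sum_u\ell_u .
\]
The monomials $a^\ell$ $(\ell\in L)$ are the characters of $S$. Some element of $L_+$ has all entries positive, so $L_+$ generates $L$. Let $D_u\in H^2(Y)$ be the class of the toric divisor of $u\in V$. Put $c_1:=\sum_uD_u$ and $y_u:=-a_u/a_0$, and consider the $H^*(Y,\C)$-valued series
\begin{equation}\label{eq:I}
I:=\frac1{a_0}\sum_{\ell}\Gamma(1+|\ell|+c_1)\prod_{u\in V}\frac{y_u^{\ell_u+D_u}}{\Gamma(1+\ell_u+D_u)} .
\end{equation}
The sum runs over the lattice points of the Mori cone of $Y$. All of them except $0$ satisfy $|\ell|>0$. The series converges for large $|a_0|$, locally uniformly on $S$.

Periods satisfy the hypergeometric system of Gelfand--Kapranov--Zelevinsky attached to $A$ \cite{Bat93}. Its rank is the normalized volume of $\Delta$, which equals $\dim H^*(Y)$, and its solutions are the functions
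\[
\Pi_\alpha:=\int_Y\alpha\cdot I\qquad(\alpha\in H^*(Y,\C))
\]
\cite{GKZ89,HLY96}. The term $\ell=0$ of $a_0\Pi_\alpha$ is a polynomial in $\sum_uD_u\log y_u\in H^2(Y,\C)$. We call it the \emph{leading polynomial} of $\Pi_\alpha$. It determines $\alpha$, since $H^2(Y)$ generates $H^*(Y)$. In particular, a nonzero period has a nonzero leading polynomial.

\begin{lemma}\label{lm:period}
If $\alpha$ is divisible by $c_1$, then $\Pi_\alpha$ is a period. In particular, this holds for $\alpha\in H^{2k}(Y,\C)$ with $2k>n$.
\end{lemma}

\begin{proof}
We apply \cite[Theorem 1.2]{Yam24} to the star triangulation of $\Delta$ (see also \cite{AGIS20}). It gives, for each choice of branches of the $\log y_u$, a period with leading polynomial
\[
\int_Y c_1\cdot\frac{\prod_u\Gamma(1+D_u)}{\Gamma(1+c_1)}\cdot\prod_uy_u^{-D_u}.
\]
This period is $\Pi_\alpha$, where $\alpha$ is $c_1$ times a unit of $H^*(Y,\C)$. A change of branches multiplies $\alpha$ by a monomial in the classes $\exp(2\pi\sqrt{-1}D_u)$, and these monomials span $H^*(Y,\C)$. The last assertion follows from the hard Lefschetz theorem.
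\end{proof}

Taking the classes of a point and of curves, we obtain periods
\begin{equation}\label{eq:varpi}
\varpi=\frac1{a_0}\sum_{\ell\in L_+}\frac{|\ell|!}{\ell!}\,y^\ell,\qquad \varpi_\ell=\varpi\cdot(\log y^\ell+e_\ell)\quad(\ell\in L).
\end{equation}
Here $\ell!:=\prod_u\ell_u!$, and $e_\ell$ is a holomorphic function of $(1/a_0,s)$ that vanishes at $1/a_0=0$.

\section{Estimates of Hodge norms}\label{sc:norm}

We normalize the Hodge norm so that
\[
h(f):=\|\Omega\|^2=\int_{Z_f}\bigl|\operatorname{Res}(\omega/f)\bigr|^2 .
\]
With a suitable normalization of the Haar measure $|\omega|^2$, the function $w\mapsto h(f-w)$ is the density of $f_*|\omega|^2$. We write $\partial:=\partial/\partial a_0$.

An \emph{arc} is a family $f(t)\in U$, defined for small $t\neq0$, whose coefficients are convergent Laurent series $a_u(t)=c_ut^{\lambda_u}(1+O(t))$ with $c_u\neq0$ $(u\in A)$. We allow ourselves to replace $t$ by a power of $t$. We define
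\[
\trop(\xi):=\min_{u\in A}\bigl(\lambda_u+\langle u,\xi\rangle\bigr)\quad(\xi\in N_\R),\qquad \nu:=\max\trop,\qquad Q:=\{\xi\mid\trop(\xi)=\nu\}.
\]
The set $Q$ is a compact polytope. A \emph{cell} is the set $\sigma\subset A$ of all $u$ attaining the minimum at some given $\xi$. Its \emph{initial form} is $f_\sigma:=\sum_{u\in\sigma}c_uz^u$. Exactly one cell $\sigma_0$ contains $0$ in the relative interior of its convex hull. We have $\dim Q=n-\dim\conv(\sigma_0)$, and
\begin{equation}\label{eq:center}
t^{-\nu}f(t)(t^\xi z)\longrightarrow f_{\sigma_0}(z)\qquad(t\to0)
\end{equation}
for rational $\xi$ in the relative interior of $Q$.

We say that the arc has \emph{rank at least $k$} if, for every cell $\sigma$, the Hessian of $f_\sigma$ has rank at least $k$ at every point of $T$ where $f_\sigma=df_\sigma=0$. We set $\Lambda:=\bigl|\log|t|\bigr|$. The symbol $\lesssim$ denotes an inequality up to a constant factor as $t\to0$. Estimates containing $\epsilon$ are asserted for every $\epsilon>0$.

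\begin{proposition}\label{pr:norm}
The following hold along any arc.
\begin{enumerate}
\item $h\gtrsim|t|^{-2\nu}\Lambda^{q}$, where $q:=\min\{\dim Q,n-1\}$.
\item If the rank is at least $2$, then $h\lesssim|t|^{-2\nu-\epsilon}$.
\item If the rank is at least $3$, then $h\lesssim|t|^{-2\nu}\Lambda^{\dim Q}$.
\item If the rank is at least $4$, then $\|\nabla_\partial\Omega\|\lesssim|t|^{-2\nu-\epsilon}$.
\end{enumerate}
\end{proposition}

\begin{proof}
We begin with (1). Take a $q$-dimensional face of $Q$ and a small closed ball in its relative interior. The cell $\sigma$ of a point $\xi$ in this ball is independent of $\xi$, and has at least two elements. The polynomials $|t|^{-\nu}f(t)(|t|^\xi z)$ approach the compact set of polynomials with support $\sigma$ whose coefficients have absolute values $|c_u|$. Each of these has a zero in $T$. Hence the rescaled hypersurfaces meet a fixed compact subset of $T$. On a fixed neighborhood of that subset, their area is bounded below by Lelong's inequality, and the gradient of the equation is bounded above. So a box of fixed size around $\xi\log|t|$, in the coordinates $\log|z_i|$, contributes $\gtrsim|t|^{-2\nu}$ to $h$. There are $\gtrsim\Lambda^q$ disjoint boxes of this kind, which proves (1).

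For the upper bounds, take a smooth function $\chi\geq0$ with compact support on $T$ such that $\sum_{j\in N}\chi(e^{-j}z)=1$. We set
\[
\mu_j:=\max_{u\in A}|a_u(t)|e^{\langle u,j\rangle},\qquad f_j(z):=\mu_j^{-1}f(t)(e^jz).
\]
Let $\rho_j$ be the density of $(f_j)_*(\chi|\omega|^2)$. Then
\begin{equation}\label{eq:sum}
h(f(t)-w)=\sum_{j\in N}\mu_j^{-2}\rho_j(w/\mu_j).
\end{equation}
Since $\trop$ is concave and piecewise affine, there is $c>0$ with $\trop(\xi)\leq\nu-c\operatorname{dist}(\xi,Q)$. Hence $\mu_j\gtrsim|t|^\nu\exp\bigl(c\operatorname{dist}(j,Q\log|t|)\bigr)$, and
\begin{equation}\label{eq:mu}
\sum_j\mu_j^{-b}\lesssim|t|^{-b\nu}\Lambda^{\dim Q}\qquad\text{for every }b>0 .
\end{equation}

Let $K\subset\C^A$ be the compact set of all limits of the $f_j$ as $t\to0$, with $j$ allowed to vary. Every $g\in K$ is a constant multiple of a translate of an initial form. To see this, let $\sigma$ be the support of $g$ and put $\xi:=j/\log|t|$. The numbers $\Lambda\cdot(\lambda_u+\langle u,\xi\rangle-\trop(\xi))$ stay bounded for $u\in\sigma$, and tend to infinity otherwise. After a correction of $\xi$ of size $O(1/\Lambda)$, the minimum is attained exactly on $\sigma$. Thus $\sigma$ is a cell, and $\lambda$ is affine on it. The factors $t^{\lambda_u}$ $(u\in\sigma)$ are then absorbed by a translation and a scaling.

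Suppose that the rank is at least $k$. We cover the zero set of $g\in K$ in the support of $\chi$ by small coordinate patches. Near a critical point, the splitting lemma with parameters writes every polynomial $\tilde g$ close to $g$ as
\[
x_1^2+\dots+x_k^2+g_1(x_{k+1},\dots,x_n).
\]
For a cutoff function $\chi_1$ on the patch, stationary phase in $2k$ real variables gives
\[
\int e^{\sqrt{-1}\operatorname{Re}(\tau\tilde g)}\chi_1|\omega|^2=O\bigl((1+|\tau|)^{-k}\bigr)\qquad(\tau\in\C),
\]
uniformly in $\tilde g$. Near a regular point the decay is faster. By compactness of $K$, for small $t$ each $\rho_j$ agrees on a fixed disk around $0$ with a function whose Fourier transform satisfies this bound, uniformly in $j$ and $t$. On that disk, the $\rho_j$ are therefore uniformly bounded
\begin{itemize}
\item in $L^b$ for every $b<\infty$ if $k=2$, by the Hausdorff--Young inequality,
\item in $C^0$ if $k=3$,
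\item in the H\"older space $C^{1,1-\eta}$ for every $\eta\in(0,1)$ if $k=4$.
\end{itemize}
Now (3) follows from \eqref{eq:sum} and \eqref{eq:mu}.

Let $m(R)$ be the mean of $h(f(t)-w)$ over $|w|\leq R$. There is an integer $n_0$ such that $f(t)-w\in U$ for $|w|\leq2|t|^{n_0}$. By regularity of the Gauss--Manin connection \cite{Del70}, the periods have moderate growth in $t$, uniformly for $|w|\leq|t|^{n_0}$. Since $h$ is a Hermitian form in the periods, Cauchy's estimates give an integer $n_1$ such that
\begin{equation}\label{eq:mean}
|\partial\bar\partial h|\lesssim|t|^{-n_1},\qquad m(R)=h+\tfrac12R^2\,\partial\bar\partial h+O(R^3|t|^{-n_1})
\end{equation}
for $R\leq|t|^{n_0+1}$. We fix $R=|t|^{n_2}$ with $n_2$ large, and take $\eta>0$ small afterwards.

If $k=2$, then H\"older's inequality gives $m(R)\lesssim R^{-\eta}\sum_j\mu_j^{\eta-2}$. Together with \eqref{eq:mu} and \eqref{eq:mean}, this proves (2). If $k=4$, we get
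\[
|\partial h|\lesssim\sum_j\mu_j^{-3},\qquad|m(R)-h|\lesssim R^{2-\eta}\sum_j\mu_j^{\eta-4}.
\]
Hence $|\partial h|\lesssim|t|^{-3\nu-\epsilon}$ and $|\partial\bar\partial h|\lesssim|t|^{-4\nu-\epsilon}$. By Griffiths transversality and the Hodge--Riemann relations,
\[
\|\nabla_\partial\Omega\|^2=2|\partial h|^2/h-\partial\bar\partial h .
\]
Combining these with (1), we obtain (4).
\end{proof}

\section{Singularities of initial forms}\label{sc:sing}

Let $g=\sum_{u\in\sigma}b_uz^u$ have support $\sigma\subset A$, and suppose that $g=dg=0$ at a point of $T$. After a translation, this point is $1$. We set
\[
B:=\sigma\cap V,\qquad p:=\dim\operatorname{span}(B),\qquad k:=|B|-p .
\]
We have $\sum_Bb_uu=0$, so $k\geq1$. The Hessian of $g$ is the quadratic form $\sum_Bb_u\langle u,\xi\rangle^2$.

\begin{lemma}\label{lm:prod}
If $Y$ is a product of projective spaces, then $B$ is the union of the vertex sets of some of the factors, and the Hessian has rank $p$.
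\end{lemma}

\begin{proof}
The relation $\sum_Bb_uu=0$ forces $b_u$ to be constant on the vertex set of each factor. The form $\sum\xi_i^2$ is nondegenerate on the hyperplane $\sum\xi_i=0$.
\end{proof}

\begin{lemma}\label{lm:rank}
Assume that the pseudo-index of $Y$ is at least $3$. If the Hessian has rank less than $4$, then $p\in\{2,3\}$, the rank is $p$, and $0$ lies in the relative interior of $\conv(B)$. When $p=2$, we have $B=\{u_1,u_2,u_3\}$ with $u_1+u_2+u_3=0$, and any two of the $u_i$ span an edge of $\Delta$.
\end{lemma}

\begin{proof}
For a facet $F$, let $\eta_F\in N$ be the linear form equal to $1$ on $F$. By \cite[Lemma 2]{Cas06}, the assumption is equivalent to $\eta_F(u)\leq-2$ for all $F$ and all $u\in V\setminus F$. Given $W\subset V$, choose $F$ so that the cone over it contains $\sum_Wu$ (cf.~the special facets of \cite{Obr07}). Then
\begin{equation}\label{eq:facet}
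0\leq\eta_F\Bigl(\sum_{u\in W}u\Bigr)\leq|W\cap F|-2|W\setminus F| .
\end{equation}
So a set of vertices that lies in no facet has at least three elements, and their sum is zero if there are exactly three. Taking $W=B$, we also get $2k\leq p$.

The Hessian is the restriction of the nondegenerate form $\sum_Bb_ux_u^2$ on $\C^B$ to the $p$-dimensional subspace $E$ of linear functions. Its rank is therefore at least $2p-|B|=p-k$. The constant function $\mathbf 1$ is orthogonal to $E$.

Suppose first that $\mathbf 1\in E$. Take a nonzero real relation $\sum_{W_+}c_uu=\sum_{W_-}c_uu$ with disjoint $W_\pm\subset B$ and $c_u>0$. The two sums of coefficients are equal. If one of $W_\pm$ lay in a facet $F$, then applying $\eta_F$ would show that the other does too. This is impossible, as the vertices of $F$ are independent. Moreover, no three elements of $B$ have sum zero. Hence $|W_\pm|\geq4$. Applying this to a relation with minimal support, we get $p\geq7$. The rank is then at least $p-k\geq p/2>3$.

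Suppose next that $\mathbf 1\notin E$. The form has rank at least $2(p+1)-|B|$ on $E\oplus\C\mathbf 1$, so the Hessian has rank at least $p-k+1$. This is at least $4$ unless $(p,k)$ is $(4,2)$, $(3,1)$ or $(2,1)$.

If $(p,k)=(4,2)$, then \eqref{eq:facet} gives $\sum_Bu=0$. It then applies to every facet $F$, and shows $|B\cap F|=4$. So the sets $B\cap F$ are the vertex sets of the facets of $\conv(B)$. This is a smooth Fano polytope of dimension $4$, with Picard number $2$ and pseudo-index at least $3$. By \cite[Theorem 1]{Cas06}, it is the polytope of $\PP^2\times\PP^2$. The rank is $4$ by Lemma~\ref{lm:prod}.

In the other two cases the rank is $p$. Up to a scalar, $(b_u)_{u\in B}$ is the only relation among the elements of $B$. Since $\mathbf 1\notin E$, we may assume that it is real with $\sum_Bb_u>0$. Applying the forms $\eta_F$, we see that $\{u\in B\mid b_u>0\}$ lies in no facet. If this set were a proper subset of $B$, it would consist of three vectors with sum zero, which is a second relation. Hence all $b_u$ $(u\in B)$ are positive. The last assertion follows from the statement after \eqref{eq:facet}.
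\end{proof}

Proposition~\ref{pr:norm} does not suffice to handle the case $p=2$. For that case we construct a period that is unusually small.

\begin{lemma}\label{lm:small}
In the situation of Lemma~\ref{lm:rank}, assume $p=2$ and $n\geq5$. Then there is a nonzero holomorphic function $\Pi$ on a neighborhood of $g$ in $\C^A$ that vanishes at $g$ and is a period at all points lying over $U$.
\end{lemma}

\begin{proof}
The plane spanned by $B$ is a union of cones of the fan of $Y$. Hence $Y$ contains $\PP^2\times(\C^*)^{n-2}$, and the classes $D_u$ with $u\notin B$ restrict to zero on $\PP^2$. Let $\alpha$ be the pushforward of a nonzero class in $H^*(\PP^2,\C)$, and set $\Pi:=\Pi_\alpha$. Since $2(n-2)>n$, this is a period by Lemma~\ref{lm:period}.

By \eqref{eq:I}, $\Pi$ is a power series in the variables $a_u$ $(u\in V\setminus B)$. Its constant term is $\Pi_0=a_0^{-1}\Phi(y)$ with $y:=y_{u_1}y_{u_2}y_{u_3}$. As $\alpha$ varies, $\Phi$ runs through the nonzero solutions of
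\[
\bigl(\theta^3-y(3\theta+1)(3\theta+2)(3\theta+3)\bigr)\Phi=0,\qquad\theta:=y\,d/dy .
\]
The polynomial $g$ corresponds to the singular point $y=1/27$. A hypergeometric equation of order three has two independent holomorphic solutions at that point. We can therefore choose $\alpha$ so that $\Phi$, continued along $(0,1/27)$, is holomorphic at $1/27$ and vanishes there.

Let $\beta\in\Z_{\geq0}^{V\setminus B}$. The coefficient of $a^\beta$ in $\Pi$ is zero unless $\sum\beta_uu$ lies in the plane of $B$. In that case $\sum\beta_uu=\sum w_iu_i$, where the $w_i$ are nonnegative integers and one of them is zero. Applying $\eta_F$ for a facet containing the other two $u_i$ gives $|w|\leq|\beta|$. Write $\partial_a^\beta$ and $\partial_a^w$ for the corresponding derivatives in the coefficients. Differentiation under the integral sign shows that $\partial_a^\beta\Pi=\partial^{|\beta|-|w|}\partial_a^w\Pi$. Hence
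\[
\Pi=\sum_\beta\frac{a^\beta}{\beta!}\,\partial^{|\beta|-|w|}\partial_a^{w}\,\Pi_0 .
\]
The operator in the term $\beta$ has order $|\beta|$. By Cauchy's estimates, the series converges for small $a_u$ $(u\in V\setminus B)$ near every point where $\Pi_0$ is holomorphic. It thus continues $\Pi$ to a neighborhood of $g$, and $\Pi(g)=\Pi_0(g)=0$. The analytic continuation of a period is a period.
\end{proof}

\section{Proof of Theorem~\ref{th:main}}\label{sc:proof}

Equivalent polynomials clearly give isomorphic Hodge structures. We prove the converse. By \cite[Theorem 1]{Cas06}, a toric Fano fourfold of pseudo-index at least $3$ is $\PP^4$ or $\PP^2\times\PP^2$. It is therefore enough to consider the following two cases:
\begin{itemize}
\item[(A)] $n\geq5$, and $Y'$ has pseudo-index at least $3$.
\item[(B)] $Y'$ is a product of projective spaces, with no factor $\PP^1$ if $n=4$.
\end{itemize}
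We first spread the isomorphism out to a correspondence (Section~\ref{sc:corr}). We then show that the correspondence preserves the pencils (Sections~\ref{sc:A} and \ref{sc:B}), and finally that it is an equivalence (Section~\ref{sc:recover}).

\subsection{The correspondence}\label{sc:corr}

Consider triples $(f,f',\varphi)$, where $\varphi\colon H_f\to H_{f'}$ is an isomorphism of rational Hodge structures with $\varphi(\Omega)=\Omega'$. Since $\Omega$ spans $F^nH_f$, the last condition can always be arranged by rescaling $f'$. By \cite{CDK95}, the triples without this condition form a countable union of algebraic varieties that are quasi-finite over $U\times U'$. On each of them $\varphi$ is flat, and hence algebraic \cite{Del70}. So our triples are covered by countably many smooth irreducible varieties $G$, on which $\varphi$ is flat. A very general $f$ occurs only on those $G$ that dominate $U$. We fix such a $G$. Equivalence is a closed condition, so it suffices to prove that $f$ and $f'$ are equivalent on a nonempty analytic open subset of $G$.

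The periods of $f$ and of $f'$ give the same local functions on $G$. By Proposition~\ref{pr:imm}, the differentials of the two projections of $G$ have the same kernel. This kernel is zero at a general point, by quasi-finiteness. By \eqref{eq:hodge}, we have $r=r'$. After shrinking $G$, we may thus assume that both projections are \'etale and that $a_0a'_0\neq0$. The vector fields $\partial$ and $\partial':=\partial/\partial a_0'$ then lift to $G$. The two polarizations differ by a flat positive self-adjoint operator, whose eigenvalues are constant. Hence the two Hodge norms agree up to bounded factors. In particular, $h\asymp h'$ on $G$.

\begin{proposition}\label{pr:pencil}
Locally on $G$, the point $s'\in S'$ is a function of $s\in S$ alone, and $a_0'=\kappa(s)a_0+b(s)$ with $\kappa\neq0$.
\end{proposition}

To prove this, we embed $G$ in a smooth variety $\overline G$ that is projective over $S$. Let $C$ be a connected component of the fiber over a general $s\in S$. It is a smooth projective curve, and it meets $\overline G\setminus G$ transversally, at general points of divisors. A local parameter $t$ at a point $c\in C$ gives two arcs $f(t)$ and $f'(t)$. As $s$ is general, Sard's theorem shows that $\sum_{u\in V}a_uz^u$ has only nondegenerate critical points. We distinguish two kinds of points.

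\begin{itemize}
\item We call $c$ \emph{finite} if $a_0(c)\neq\infty$. The initial forms of $f(t)$ are then $f(0)$ and its restrictions to the faces of $\Delta$. The rank is at least $4$, $\nu=0$, and $Q$ is a point. Proposition~\ref{pr:norm} gives
\begin{equation}\label{eq:fin}
h\asymp1,\qquad\|\nabla_\partial\Omega\|\lesssim|t|^{-\epsilon}.
\end{equation}
\item Otherwise we call $c$ \emph{infinite}. All cells of $f(t)$ are then affinely independent, so no initial form is singular. We have $\nu=\ord a_0$ and $\dim Q=n$. Hence
\begin{equation}\label{eq:inf}
|a_0|^{-2}\Lambda^{n-1}\lesssim h\lesssim|a_0|^{-2}\Lambda^{n}.
\end{equation}
\end{itemize}

\begin{lemma}\label{lm:match}
If $f'(t)$ has rank at least $2$, then $\nu'=\nu$. If in addition $c$ is finite, then $Q'$ is a point.
\end{lemma}

\begin{proof}
Compare (1) and (2) of Proposition~\ref{pr:norm} for $f'(t)$ with \eqref{eq:fin} and \eqref{eq:inf}, using $h\asymp h'$.
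\end{proof}

On a sector, the Hodge norm of a flat section is bounded by a power of $\Lambda$ \cite{Sch73}. For a vector field $X$ along an arc, we therefore have
\begin{equation}\label{eq:schmid}
|X\Pi|\lesssim|t|^{-\epsilon}\,\|\nabla_X\Omega\|\qquad\text{for every period }\Pi .
\end{equation}

\subsection{Proof of Proposition~\ref{pr:pencil} in case (A)}\label{sc:A}

\begin{lemma}\label{lm:four}
At every $c\in C$, the arc $f'(t)$ has rank at least $4$.
\end{lemma}

\begin{proof}
Suppose not. By Lemma~\ref{lm:rank}, the only cell that violates the condition is $\sigma_0'$. It has dimension $p\in\{2,3\}$, and the arc has rank at least $p$. We have $\dim Q'=n-p>0$, so $c$ is infinite by Lemma~\ref{lm:match}. If $p=3$, then Proposition~\ref{pr:norm}(3) gives $h'\lesssim|a_0|^{-2}\Lambda^{n-3}$, contrary to \eqref{eq:inf}.

Let $p=2$, and let $\Pi$ be the function given by Lemma~\ref{lm:small} for $f'_{\sigma'_0}$. Periods are invariant under translation and homogeneous of degree $-1$. By \eqref{eq:center}, we obtain a nonzero period of $f'$ that is $O(|t|^{-\nu'+\delta})$ along the arc, for some $\delta>0$. It is thus $o(|a_0|^{-1})$. The point $c$ is general on a divisor of $\overline G$. At nearby points of that divisor, the orders $\lambda'_u$ are the same and the initial form is still singular. So the same period satisfies the same estimate for all $s$ in an open subset of $S$. It is also a nonzero period of $f$, and the estimate shows that its leading polynomial is zero. This contradicts Section~\ref{sc:limit}.
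\end{proof}

By Lemmas~\ref{lm:match} and \ref{lm:four}, Proposition~\ref{pr:norm}(4), and \eqref{eq:schmid}, every period $\Pi$ satisfies
\begin{equation}\label{eq:bound}
|\partial'\Pi|\lesssim|t|^{-2\nu-\epsilon}
\end{equation}
at every point of $C$. Consider the meromorphic functions $\partial'a_0$ and $\partial'\log a^\ell$ $(\ell\in L)$ on $C$.

At a finite point, Proposition~\ref{pr:imm} shows that some periods form a coordinate system on $P$ near $f(0)$. By \eqref{eq:bound}, our functions are $O(|t|^{-\epsilon})$, and hence holomorphic.

At an infinite point, we use \eqref{eq:varpi}. We have
\[
d\log\varpi=-d\log a_0+O(1/a_0),\qquad d(\varpi_\ell/\varpi)=d\log a^\ell-|\ell|\,d\log a_0+O(1/a_0),
\]
where the errors are measured in the frame given by $d\log a_0$ and the $d\log a^\ell$. By \eqref{eq:bound}, the values of these forms on $\partial'$ are $O(|a_0|^{-1+\epsilon})$. Hence $\partial'\log a^\ell$ vanishes at $c$, and $\partial'a_0$ is holomorphic there.

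Since $C$ is compact, $\partial'\log a^\ell=0$ and $\partial'a_0$ is constant on $C$. Thus $\partial'=\kappa(s)^{-1}\partial$ for a locally defined function $\kappa$ of $s$. This is the assertion.\qed

\subsection{Proof of Proposition~\ref{pr:pencil} in case (B)}\label{sc:B}

\begin{lemma}\label{lm:two}
At every finite $c\in C$, the arc $f'(t)$ has rank at least $2$.
\end{lemma}

\begin{proof}
Suppose not. By Lemma~\ref{lm:prod}, we have $Y'=\PP^1\times Y_1$, and there is a singular initial form with support $\sigma_0'=\{0,e,-e\}$, where $\pm e$ are the vertices of the first factor. In particular $n\geq5$. By \eqref{eq:center}, we can rescale and translate $f'(t)$ so that $a'_ea'_{-e}=1$, $a_0'\to2$, and all other coefficients tend to $0$.

For a toric Fano manifold $Y$, put
\[
J_Y(\tau):=\sum_\ell\prod_u\frac{(-\tau a_u)^{\ell_u+D_u}}{\Gamma(1+\ell_u+D_u)},
\]
with the same range of summation as in \eqref{eq:I}. Termwise integration gives $I=\int_0^\infty e^{-a_0\tau}J_Y(\tau)\,d\tau$ for large $\operatorname{Re}a_0$. We have $J_{Y'}=J_{\PP^1}J_{Y_1}$, and the components of $J_{\PP^1}$ span the same space as the Bessel functions $I_0(2\tau)$ and $K_0(2\tau)$. Set $\gamma:=c_1(Y_1)$ and
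\[
\Pi:=\int_0^\infty e^{-a_0'\tau}K_0(2\tau)\Bigl(\int_{Y_1}\gamma^{n-3}J_{Y_1}(\tau)\Bigr)d\tau .
\]
For large $\operatorname{Re}a'_0$, this is $\Pi_\alpha$ with $\alpha$ divisible by $\gamma^2=c_1(Y')\,(\gamma-c_1(\PP^1))$. So it is a period by Lemma~\ref{lm:period}. When the coefficients belonging to $Y_1$ are small, $J_{Y_1}$ has small exponential type, and the integral converges for $\operatorname{Re}a_0'>0$. Hence $\Pi$ is a period along our arc as well.

The class $\delta:=\sum_u(\ord a'_u)D_u$, summed over the vertices of $Y_1$, is ample on the product $Y_1$. By dominated convergence,
\[
\frac{\Pi}{(\log t)^2}\longrightarrow\frac12\int_{Y_1}\gamma^{n-3}\delta^2\cdot\int_0^\infty e^{-2\tau}K_0(2\tau)\,d\tau\neq0 .
\]
On the other hand, $Z_{f(0)}$ has at most nodes. By the Picard--Lefschetz formula, the monodromy along $f(t)$ has no Jordan block of size greater than $2$. So no period contains $(\log t)^2$ in its expansion, and we have a contradiction.
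\end{proof}

Let $c$ be finite. By Lemmas~\ref{lm:match} and \ref{lm:two}, we have $\nu'=0$, and $0$ lies in the interior of $\conv(\sigma_0')$. For a product of projective spaces, this forces $V'\subset\sigma_0'$. Hence $f'(t)$ converges in $P'$. The limit has at most nodes by Lemma~\ref{lm:prod}. We apply Proposition~\ref{pr:imm} to this limit, and use \eqref{eq:fin} and \eqref{eq:schmid}. It follows that $\partial a_0'$ and $\partial\log a'^{\ell}$ $(\ell\in L')$ are holomorphic at $c$.

At an infinite point, $\partial\log a'^\ell=O(1/a_0)$, as holds for the logarithmic derivative of any meromorphic function on $C$. Thus $\partial\log a'^\ell=0$, and $s'$ is constant on $C$. The cells of $f'(t)$ then either contain $V'$ or are affinely independent. So $f'(t)$ has rank at least $4$ at the infinite points too. Lemma~\ref{lm:match} gives $\ord a_0'\geq\nu'=\ord a_0$ there. Hence $\partial a_0'$ is holomorphic on all of $C$, and so it is constant. It is nonzero because $G\to U'$ is \'etale.\qed

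\subsection{Reconstruction of the polytope}\label{sc:recover}

We let $s$ vary in a small open set on which the algebraic functions $s'(s)$, $\kappa(s)$, $b(s)$ of Proposition~\ref{pr:pencil} are defined, and continue the identities between periods to large $a_0$. For $\ell\in L'$, put $\hat y^\ell:=a'^\ell/(-\kappa a_0)^{|\ell|}$. As $\ell$ runs through a basis of $L'$, we get $r$ algebraically independent algebraic functions $\hat y_1,\dots,\hat y_r$ of $(a_0,s)$. Their logarithms are algebraically independent over the field of algebraic functions, as one sees from monodromy.

The period $\varpi$ is also a period of $f'$. Let $R$ be its leading polynomial as such. Letting $a_0\to\infty$ gives $R(\log\hat y)=\kappa(s)$. Hence $R$ and $\kappa$ are constant, and $\varpi=\kappa\varpi'$. No element of $L_+$ has $|\ell|=1$, so $\varpi=a_0^{-1}+O(a_0^{-3})$. The same holds for $\varpi'$, and we get $b=0$. After replacing $f'$ with $f'/\kappa$, we have
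\[
a_0'=a_0,\qquad y'^\ell=\hat y^\ell,\qquad\varpi=\varpi' .
\]

The same argument for $\varpi_\ell$ shows that $\log y^\ell=R_\ell(\log\hat y)$ for a polynomial $R_\ell$. Differentiating, we see that the values of the partial derivatives of $R_\ell$ at $\log\hat y$ are algebraic functions. So $R_\ell$ is affine. Thus there are a linear isomorphism $\phi\colon L'_\C\to L_\C$ and a character $\chi$ of $L'$ such that $y'^\ell=\chi(\ell)\,y^{\phi(\ell)}$. The dependence on $a_0$ shows that $|\phi(\ell)|=|\ell|$.

We compare the coefficients of each power of $a_0$ in $\varpi=\varpi'$. They are finite sums of exponentials of linear forms in the $\log a_u$. By linear independence of exponentials, $\phi(L'_+)=L_+$. We identify $L'$ with $L$ by $\phi$, and regard $D_u$ and $D'_u$ as integral linear forms on $L$. Then
\begin{equation}\label{eq:fact}
\prod_{u\in V'}D'_u(\ell)!=\chi(\ell)\prod_{u\in V}D_u(\ell)!\qquad(\ell\in L_+).
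\end{equation}
Fix $e\in L_+$ at which all these forms are positive. Dividing \eqref{eq:fact} for $\ell+e$ by \eqref{eq:fact} for $\ell$, we obtain an identity of polynomials
\[
\prod_{u\in V'}\prod_{i=1}^{D'_u(e)}(D'_u+i)=\chi(e)\prod_{u\in V}\prod_{i=1}^{D_u(e)}(D_u+i).
\]
Let $\pi$ be a primitive linear form with $\pi(e)>0$. A form $D_u=d\pi$ contributes the zeros $\pi=-i/d$. Among all zeros of the form $\pi=\text{const}$, the one closest to the origin determines the largest $d$ that occurs. Hence the largest multiples of $\pi$ on the two sides agree. We cancel their factors and repeat.

This gives a bijection $V\cong V'$ with $D_u=D'_u$, and then $\chi=1$ by \eqref{eq:fact}. The bijection identifies $L\subset\Z^V$ with $L'\subset\Z^{V'}$. It therefore induces an isomorphism $M=\Z^V/L\cong M'$ that maps $\Delta$ onto $\Delta'$. Under this isomorphism we have $a_0=a_0'$, and $a^\ell=a'^\ell$ for all $\ell\in L$. Hence $f'$ is a translate of $f$, and Theorem~\ref{th:main} follows.\qed

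\section{Example}\label{sc:ex}

Let $Y=\PP^{n_1}\times\dots\times\PP^{n_r}$ with $n=\sum n_i\geq5$, or let $Y=\PP^2\times\PP^2$. The mirror family is defined by
\[
f=a_0+\sum_{i=1}^r\Bigl(z_{i,1}+\dots+z_{i,n_i}+\frac{s_i}{z_{i,1}\cdots z_{i,n_i}}\Bigr),
\]
and $y_i:=s_i/(-a_0)^{n_i+1}$ are coordinates on a dense open subset of $U/\C^*$. The automorphisms of $\Delta$ act on these coordinates by permuting factors of equal dimension. By Theorem~\ref{th:main}, the rational Hodge structure of a very general member determines $(y_1,\dots,y_r)$ up to such permutations. In particular, it determines the unordered pair $\{y_1,y_2\}$ for the mirror of the bicubic threefold, and the unordered set $\{y_1,\dots,y_n\}$ for $Y=(\PP^1)^n$.

\end{document}
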